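# The optimal crossing lemma for Jordan curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ Jordan curves in general position with $T\ge 4n$ touching pairs have $\Omega(T\log(T/n))$ crossing points. This bound is best possible and settles a conjecture of Pach, Rubin and Tardos, whose bound was $\Omega(T(\log\log(T/n))^{1/504})$. We also show that the optimal constant tends to a limit as $T/n\to\infty$. The proof redraws the curves by a circle packing, shows that they are then almost straight at most places and scales, and deduces that the extremal function is nearly superadditive.

## 1. Introduction

A *curve* is a Jordan arc or a closed Jordan curve in the plane. A finite family of curves is in *general position* if no three curves have a common point and any two have finitely many. A common point of two curves is a *crossing* if one curve passes there from one side of the other to the other side. Two curves *touch* if they have exactly one common point and it is not a crossing. That point is a *touching*.

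Throughout, $n$, $T$ and $X$ are the numbers of curves, touchings and crossings of a family in general position. Two curves may cross any finite number of times. Logarithms are binary.

### Previous results

Richter and Thomassen [14] conjectured that $n$ pairwise intersecting closed curves have at least $(1-o(1))n^2$ intersection points. Only touching pairs can violate this, which raises the question of how many crossings are forced by many touchings.

* Fox, Frati, Pach and Pinchasi [4] considered two families of $m$ bi-infinite $x$-monotone curves, where each curve of the first touches each curve of the second from above. They showed that the least possible number of crossings is $\Theta(m^2\log m)$.
* Pach, Rubin and Tardos [10] proved $X=\Omega(T\sqrt{\log t/\log\log t})$, where $t=T/n$ is large, for arbitrary bi-infinite $x$-monotone curves. They proved the same bound for pairwise intersecting closed curves forming two equal classes with all touchings between the classes present.
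* In [11] they proved the Richter–Thomassen conjecture. They showed that the number of intersection points is $\Omega(T(\log\log n)^{1/12})$ for pairwise intersecting curves, and $\Omega(T(\log\log(T/n))^{1/504})$ in general.

They conjectured that the correct general bound is $\Omega(T\log(T/n))$ [11, Conjecture 1]. To my knowledge their general bound has not been improved; see [1] for a recent account. Stronger bounds hold when each pair of curves meets a bounded number of times [2]. The different problem of counting crossing *pairs* was solved in [13].

### New results

We prove the conjecture.

**Theorem 1.** *There is an absolute constant $c>0$ such that every family of $n$ curves in general position with $T\ge4n$ touchings satisfies*
$$X\ \ge\ c\,T\log(T/n).$$

The conjecture in [11] counts all intersection points, including touchings, so it is trivial for $T<4n$. Disjoint copies of the construction of [4], a version of which is given in Lemma 4, show that Theorem 1 is tight up to the constant.

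For $x\ge2$, let
$$f(x)=\inf\{X/T:\ T\ge 2^x n\},$$
where the infimum is over all nonempty families in general position. Theorem 1 says that $f(x)\ge cx$. We prove a more precise statement, analogous to the existence of the midrange crossing constant for graphs [12].

**Theorem 2.** *The limit $\lambda=\lim_{x\to\infty}f(x)/x$ exists, and $0<\lambda\le 3/4$.*

We do not determine $\lambda$. Theorem 1 also improves the error term in the Richter–Thomassen theorem, for which [11] gives $O(n^2/(\log\log n)^{1/12})$.

**Corollary 3.** *Any $n$ pairwise intersecting closed curves in general position have at least $n^2-O(n^2/\log n)$ intersection points.*

*Proof.* Let $n$ be large. If $T\ge(2/c)n^2/\log n$, then Theorem 1 gives $X\ge n^2$. Otherwise, note that two intersecting closed curves that do not touch have at least two common points. So there are at least $2\binom n2-T$ intersection points. ∎

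### Outline

The proofs in [10, 11] use charging schemes. We instead show that $f(x_1+x_2)$ is almost as large as $f(x_1)+f(x_2)$. Given a family with $T/n\approx2^{x_1+x_2}$, we cut the plane into cells, each meeting about $2^{x_1}$ curves, and form two new families.

* The *coarse* family is a sparse random sample of the curves, straightened inside the cells. It has $T/n\approx 2^{x_2}$. It pays, essentially, only for the crossings forced by the order of the curves on the cell boundaries.
* The *fine* family consists of the pieces of curves inside the cells. It has $T/n\approx2^{x_1}$.

The difficulty is that the forced crossings occur in both families. To remove them from the fine family, we redraw the curves by a circle packing. At a typical scale most pieces are then nearly straight. Nearly straight pieces that touch are nearly parallel, while few pairs of nearly parallel pieces meet at all. Separating the pieces by direction therefore keeps almost all touchings and removes almost all forced crossings.

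Besides elementary plane topology, we use only Koebe's circle packing theorem and the Hardy–Littlewood maximal inequality. Several ideas are borrowed from other settings:

* comparing length with area in a circle packing, from the geometric proof of the planar separator theorem [9];
* summing the bending of a curve over all scales, from Jones's travelling salesman theorem [5] and Carleson's embedding theorem (see [15]);
* the minimality argument of Section 5.1, from Mader [8];
* the use of near superadditivity, from de Bruijn and Erdős [3].

We write $A\lesssim B$ for $A=O(B)$. All implied constants are absolute. A *power of two* may have a negative exponent.

## 2. Reduction to a splitting inequality

The union of a family in general position is a plane graph. It can be redrawn with polygonal edges and the same cyclic orders at the vertices. Open each closed curve by deleting a short piece that meets no other curve. If an arc ends on another curve, prolong it slightly without creating a crossing. Finally, pull the curves apart at all common points that are neither crossings nor touchings. None of this changes $(n,T,X)$.

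So we may work with *configurations*: finite families of polygonal arcs in general position in which no arc ends on another and every common point is a crossing or a touching. The *disjoint union* of configurations is obtained by translating them far apart. The parameters $n,T,X$ are additive under this operation.

**Lemma 4.** *The function $f$ is nondecreasing, and $\frac1{12}\le f(x)\le\frac34(x+2)$ for $x\ge2$.*

*Proof.* Monotonicity is clear. At each crossing of a configuration, delete a short piece of one curve. We obtain $n+X$ arcs with $T$ touching pairs and no crossings. Their touching graph is planar: replace each touching by a short connecting edge and contract the arcs. Hence $T\le3(n+X)$, and $T\ge4n$ implies $X\ge T/12$.

For the upper bound, let $m=2^k$. Run $m$ red wires from left to right above a horizontal line, and $m$ blue wires below it. We make every red wire touch every blue wire, by recursion. If $m=1$, let the two wires touch on the line. Otherwise split each colour into two blocks of $m/2$ consecutive wires. Apply the construction four times to the two blocks currently next to the line. Between applications, exchange the red blocks, then the blue blocks, then the red blocks.

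Each exchange costs $m^2/4$ crossings, so by induction $X=\frac34m^2k$. Also $T=m^2$ and $T/n=2^{k-1}$. Take $k=\lceil x\rceil+1$. ∎

Put $\alpha=1/1000$. The main work is to prove the following.

**Proposition 5.** *If $x$ is sufficiently large, $x_1,x_2\ge x/4$ and $x_1+x_2\le x-x^{1-\alpha}$, then*
$$f(x_1)+f(x_2)\le(1+x^{-\alpha})f(x).$$

*Proof of Theorems 1 and 2 from Proposition 5.* Fix a sufficiently large $y$. Put $\varepsilon_i=(2^iy)^{-\alpha}\le1/4$, and define $p_0=1$ and $p_{i+1}=p_i/(1-\varepsilon_i)$. The numbers $p_i$ increase to a limit $p=1+O(y^{-\alpha})$. We claim that
$$f(myp_i)\ge mf(y)/p_i\qquad\text{for all integers }1\le m\le2^i.$$

This is trivial for $i=0$. In passing from $i$ to $i+1$, the case $m\le2^i$ follows from monotonicity. For $2^i<m\le2^{i+1}$, put
$$x=myp_{i+1},\qquad x_1=\lfloor m/2\rfloor yp_i,\qquad x_2=\lceil m/2\rceil yp_i.$$
Then $x^{-\alpha}\le\varepsilon_i$, $x_1+x_2=(1-\varepsilon_i)x$ and $x_2\ge x_1\ge(1-\varepsilon_i)x/3\ge x/4$. Proposition 5 and the induction hypothesis give
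$$f(x)\ge \frac{mf(y)}{(1+\varepsilon_i)p_i}\ge \frac{mf(y)}{p_{i+1}},$$
which proves the claim.

Thus $f(myp)\ge mf(y)/p$ for every positive integer $m$, and so
$$\liminf_{x\to\infty}\frac{f(x)}x\ge\frac1{p^2}\cdot\frac{f(y)}y>0.$$
Letting $y\to\infty$ shows that the lower limit is at least the upper limit. With Lemma 4, this proves Theorem 2. Since also $f\ge1/12$, we have $f(x)\ge cx$ for all $x\ge2$, which is Theorem 1. ∎

## 3. A drawing in which the curves rarely bend

### 3.1. Packed drawings

Koebe's theorem [6] states that the vertices of a simple plane triangulation can be represented by closed discs with disjoint interiors, so that adjacent vertices have tangent discs. Joining the centres of these discs gives a plane drawing. A triangulation has a unique embedding in the sphere up to reflection [16], so the cyclic orders at the vertices are all preserved or all reversed.

Given a configuration, form the plane graph whose vertices are the ends, touchings and crossings, and subdivide each edge once. This is a simple graph with
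$$N=3(n+T+X)$$
vertices and maximum degree at most 4. Add vertices and edges to obtain a simple triangulation, apply Koebe's theorem, and discard what was added.

We obtain a configuration with the same $(n,T,X)$, which we call *packed*. It is covered by $N$ discs $\Delta_v$ with disjoint interiors, and inside each disc it consists of at most four radii. In Sections 3 and 4 we fix a packed configuration.

Let $\mu(U)$ be the total length of the curves in a set $U$. All squares are closed and axis-parallel. For a square $Q$, let $r(Q)$ be its side length and $AQ$ the concentric square of side $Ar(Q)$. For a function $g\ge0$, let $g_Q$ be its average over $Q$, and let $g^*(z)=\sup_{Q\ni z}g_Q$. The Hardy–Littlewood maximal inequality states that $\|g^*\|_2\lesssim\|g\|_2$; see [15].

With $\rho_v$ the radius of $\Delta_v$, define
$$u=\sum_v\rho_v^{-1}\mathbf 1_{\Delta_v},\qquad w=u^*,\qquad \kappa(Q)=r(Q)\,w_Q.$$
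One should think of $\kappa(Q)$ as a bound on the number of times the curves pass through $Q$. Since $\int u^2=\pi N$, the maximal inequality and Cauchy–Schwarz give
$$\int w^2\lesssim N,\qquad \int ww^*\lesssim N,\qquad \kappa(Q)^2\le\int_Qw^2. \tag{1}$$
In particular, $\sum\kappa(Q)^2\lesssim N$ for any family of squares with disjoint interiors.

**Lemma 6.** *For every square $Q$ of side $r$ and every $A\ge1$,*
$$\mu(AQ)\lesssim A^2r\,(\kappa(Q)+1).$$

*Proof.* The discs of radius at most $Ar$ that meet $AQ$ lie in $5AQ$. Each carries length at most $4\rho_v=\frac4\pi\int_{\Delta_v}u$. Since $u_{5AQ}\le w(z)$ for all $z\in Q$, together they carry length $O(A^2r^2w_Q)$.

A larger disc that meets $AQ$ contains a disc of radius $Ar$ lying in $5AQ$. So there are $O(1)$ larger discs, and each contributes $O(Ar)$ to $\mu(AQ)$. ∎

A *dyadic grid* consists of the squares $\xi+r([i,i+1]\times[j,j+1])$, where $\xi\in\mathbb R^2$ is fixed, $r$ is a power of two and $i,j\in\mathbb Z$. It is *generic* if no grid line contains a vertex of the drawing and no curve passes through a corner of a grid square. Almost every $\xi$ gives a generic grid. In Sections 3 and 4 we fix any generic grid and call its squares *dyadic*.

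### 3.2. Bends

A subarc of a curve is an *$s$-bend* if at least one of the following holds:

1. it has ends $y,y'$ and contains a point $z$ with $|y-z|+|z-y'|\ge|y-y'|+s$;
2. it has length at least $s$ and contains an end of the curve.

Two subarcs *overlap* if they lie on the same curve and share a subarc of positive length.

**Lemma 7.** *Let $\Gamma$ be a subarc of a curve, of length $|\Gamma|$. Let $m_\Gamma(s)$ be the maximum number of non-overlapping $s$-bends in $\Gamma$. Then, summing over all powers of two,*
$$\sum_s s\,m_\Gamma(s)\le12|\Gamma|.$$

*Proof.* There are at most two non-overlapping bends of the second kind, and none if $s>|\Gamma|$. They contribute at most $4|\Gamma|$.

For a finite set $\Pi\subset\Gamma$, let $\operatorname{len}(\Pi)$ be the length of the polygonal path that joins the ends of $\Gamma$ through the points of $\Pi$ in order. Adding points never decreases this length. Put
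$$V(s)=\sup_\Pi\big(\operatorname{len}(\Pi)-s|\Pi|\big)\in[0,|\Gamma|].$$

Take $m$ non-overlapping $s$-bends of the first kind, and any $\Pi$. Suppose that exactly $j$ of these bends have no point of $\Pi$ in their interior, so that $|\Pi|\ge m-j$. Add the three points $y,z,y'$ of each of these $j$ bends to $\Pi$. The length grows by at least $js$. Hence
$$V(s/4)\ge\operatorname{len}(\Pi)+js-\tfrac s4(|\Pi|+3j)\ge\operatorname{len}(\Pi)-s|\Pi|+\tfrac s4m.$$
Thus $sm\le4(V(s/4)-V(s))$. The sum over $s$ telescopes to at most $8|\Gamma|$. ∎

For a positive integer $A$ and a power of two $\delta$, let $b_{A,\delta}(Q)$ be the maximum number of non-overlapping $\delta r(Q)$-bends contained in $AQ$. In the next lemma the squares may have any number of different sizes and may be nested.

**Lemma 8.** *If $\mathcal F$ is a finite set of dyadic squares, each with $\kappa(Q)\ge1$, then*
$$\sum_{Q\in\mathcal F}b_{A,\delta}(Q)\,\kappa(Q)\lesssim A^4\delta^{-1}N.$$

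*Proof.* Write $b=b_{A,\delta}$ and fix $Q_0\in\mathcal F$. The dyadic squares $Q\subseteq Q_0$ of a given side $r$ can be coloured with $O(A^2)$ colours so that the squares $AQ$ of each colour are disjoint. Therefore the sum of $b(Q)$ over these squares is $O(A^2\sum_\Gamma m_\Gamma(\delta r))$. Here $\Gamma$ runs over the components of the intersections of the individual curves with $AQ_0$. Multiply by $r$ and sum over $r$. Lemmas 7 and 6 give
$$\sum_{Q\subseteq Q_0}b(Q)r(Q)\lesssim A^2\delta^{-1}\mu(AQ_0)\lesssim A^4\delta^{-1}\int_{Q_0}w. \tag{2}$$

For $t>0$, the maximal members of $\{Q\in\mathcal F:w_Q>t\}$ have disjoint interiors and lie in $\{w^*>t\}$. Applying (2) to them, we obtain
$$\sum_{Q\in\mathcal F}b(Q)\kappa(Q)=\int_0^\infty\sum_{\substack{Q\in\mathcal F\\ w_Q>t}}b(Q)r(Q)\,dt\lesssim A^4\delta^{-1}\int_0^\infty\Big(\int_{\{w^*>t\}}w\Big)dt.$$
The last double integral equals $\int ww^*$, which is $O(N)$ by (1). ∎

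## 4. Separating the pieces by direction

Let $\eta$ be a sufficiently small power of two, and put
$$\gamma=\eta^2,\qquad\Lambda=\eta^{-16}.$$
A dyadic square $Q$ is *admissible* if $\kappa(Q)\ge1/\eta$ and no curve is contained in $4\Lambda Q$.

The *core* of $Q$ is $(1-2\eta)Q$. A *piece* of $Q$ is a component of the intersection of one curve with $Q$. A *strand* of $Q$ is a piece that meets the core.

If $Q$ is admissible, each strand reaches $\partial Q$ and so has length at least $\eta r(Q)$. Each curve meeting $Q$ has length at least $r(Q)$ in $3Q$. By Lemma 6,
$$Q\text{ has }O(\kappa(Q)/\eta)\text{ strands and meets }O(\kappa(Q))\text{ curves.} \tag{3}$$

Let $T(Q)$ be the number of touchings in $Q$. Given a partition of the strands of $Q$ into *clusters*, define:

* $I(Q)$, the number of intersecting pairs of strands that lie in a common cluster;
* $L(Q)$, the number of touchings in the core whose two strands lie in different clusters.

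**Proposition 9.** *Let $\mathcal F$ be a finite set of admissible squares. One can partition the strands of each $Q\in\mathcal F$ into clusters so that*
$$I(Q)\lesssim\eta\int_{2Q}w^2+I'(Q),\qquad L(Q)\lesssim\eta\,T(Q)+L'(Q),$$
*where the numbers $I'(Q),L'(Q)\ge0$ satisfy*
$$\sum_{Q\in\mathcal F}I'(Q)\lesssim\eta^{-242}N,\qquad\sum_{Q\in\mathcal F}L'(Q)\lesssim\eta^2N.$$

We will apply this to many scales at once and then choose a scale at which the errors $I'$ and $L'$ are small. The large factor $\eta^{-242}$ will be harmless. The small factor $\eta^2$ is essential, because $T$ is much smaller than $N$. It comes from Lemma 11.

### 4.1. Straight strands

Let $Q$ be admissible, of side $r$. Put $S=4\Lambda Q$ and $h=2r/\Lambda$.

Suppose a subarc in $S$ is not a $\Lambda^{-3}r$-bend. Then it lies in an ellipse whose foci are its ends, at distance $d\le6\Lambda r$, and whose major axis is $d+\Lambda^{-3}r$. The semi-minor axis is at most $h$. Hence:
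$$\text{such a subarc stays within distance }h\text{ of the segment joining its ends.} \tag{4}$$

The *extension* $\sigma^+$ of a strand $\sigma$ is the component containing $\sigma$ of the intersection of its curve with $S$. It reaches $\partial S$, since $Q$ is admissible. Call $\sigma$ *straight* if $\sigma^+$ contains no $\Lambda^{-3}r$-bend.

If $\sigma$ is straight, then $\sigma^+$ contains no end of the curve, so it joins two points of $\partial S$ through the interior of $S$. The line through these two points is the *axis* of $\sigma$. By (4), $\sigma^+$ stays within $h$ of the axis.

Suppose an extension contains $m\ge2$ strands. Choose a core point on each. The subarc between two consecutive chosen points reaches $\partial Q$, which is at distance $\eta r>h$ from the convex core. By (4), these $m-1\ge m/2$ subarcs are $\Lambda^{-3}r$-bends.

This has two consequences. First, distinct straight strands have distinct extensions. Second, the number $e(Q)$ of strands that are not straight is at most $2b_{4\Lambda,\Lambda^{-3}}(Q)$. Lemma 8 now gives
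$$\sum_{Q\in\mathcal F}e(Q)\kappa(Q)\lesssim\Lambda^7N. \tag{5}$$

### 4.2. Guides and kinks

A *guide* of a strand $\sigma$ of $Q$ is a straight strand of $Q$ that equals $\sigma$ or touches $\sigma$.

**Lemma 10.** *If $\tau$ is a guide of $\sigma$, then the axis of $\tau$ has a unit normal $\nu$ such that $\langle y-z,\nu\rangle\le2r$ for all $y\in\sigma^+$ and $z\in Q$.*

*Proof.* Every point of $Q$ is within $\sqrt2r+h$ of the axis of $\tau$. The points of $S$ at distance more than $h$ from this axis form two convex sets. They avoid $\tau^+$ and meet different arcs of $\partial S\setminus\tau^+$. So they lie in different components of $S\setminus\tau^+$.

The arc $\sigma^+$ either equals $\tau^+$, or meets it in a single point without crossing. In either case it misses one of the two convex sets. Let $\nu$ point towards that set. Then $\langle y-z,\nu\rangle\le\sqrt2r+2h\le2r$. ∎

A strand is *kinked* if it has two guides whose axes make an angle of at least $\gamma$. Angles between lines are taken in $[0,\pi/2]$. Let $k(Q)$ be the number of curves that have a kinked strand in $Q$.

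A kink is located to within distance about $r$, but it makes the curve bend at the much larger scale $\Lambda r$. This is why kinks are rare.

**Lemma 11.** *Let $P$ be a dyadic square of side $R=\Lambda r$. Summing over the admissible squares $Q\subset P$ of side $r$,*
$$\sum_Q k(Q)\lesssim\gamma^{-5}\,b_{3,\gamma^2/512}(P).$$

*Proof.* For each such $Q$ and each curve counted by $k(Q)$, choose a kinked strand $\sigma$ of that curve and *mark* a core point $z$ on it. Marks on the same curve belong to different squares.

A subarc through $z$ of diameter at most $R$ lies in $4\Lambda Q$, hence in $\sigma^+$. By Lemma 10 there are unit vectors $\nu_1,\nu_2$, depending on the mark and making an angle in $[\gamma,\pi-\gamma]$, such that
$$\langle y-z,\nu_i\rangle\le2r\qquad(i=1,2) \tag{6}$$
for every point $y$ of such a subarc.

*Step 1: a subarc of diameter at most $R$ carries $O(\gamma^{-5})$ marks.*

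Fix $\lceil4\pi/\gamma\rceil$ equally spaced unit vectors. For each mark, the cone spanned by $\nu_1,\nu_2$ contains two consecutive ones, $\nu$ and $\nu'$. Choose such a pair and call it the *type* of the mark.

Both $\nu$ and $\nu'$ are combinations of $\nu_1,\nu_2$ with coefficients between $0$ and $1/\sin\gamma\le2/\gamma$. If two marks $z,z'$ on the subarc have the same type, apply (6) at both to get
$$|\langle z-z',\nu\rangle|\le 8r/\gamma,\qquad |\langle z-z',\nu'\rangle|\le8r/\gamma.$$
The angle between $\nu$ and $\nu'$ lies in $[\gamma/4,\gamma/2]$, so $|z-z'|\lesssim r/\gamma^2$. Hence each of the $O(1/\gamma)$ types occurs $O(\gamma^{-4})$ times.

*Step 2: each mark lies in a bend.*

From a mark $z$, follow its curve in each direction until it first reaches distance $R/8$ from $z$ or ends. Call the resulting subarc $W_z$. It lies in $3P$. We claim that it is a $\gamma^2R/512$-bend.

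By admissibility, at least one direction reaches distance $R/8$. If the other reaches an end of the curve, the claim follows. Otherwise the ends of $W_z$ are $y=z+\frac R8v$ and $y'=z+\frac R8v'$, with $v,v'$ unit vectors. By (6),
$$\langle v,\nu_i\rangle\le 16/\Lambda,\qquad \langle v',\nu_i\rangle\le16/\Lambda\qquad(i=1,2).$$

The line spanned by $v$ makes an angle of at least $\gamma/2$ with one of the two axes. For the corresponding $i$ we have $|\langle v,\nu_i\rangle|\ge\gamma/3$. Since $16/\Lambda\le\gamma/12$, this forces $\langle v,\nu_i\rangle\le-\gamma/3$, and so $\langle v+v',\nu_i\rangle\le-\gamma/4$. Thus
$$|v-v'|=\sqrt{4-|v+v'|^2}\le2-\gamma^2/64.$$
Therefore $|y-z|+|z-y'|-|y-y'|\ge\gamma^2R/512$, as claimed.

To finish, take a maximal non-overlapping family of arcs $W_z$. It has at most $b_{3,\gamma^2/512}(P)$ members, and every $W_{z'}$ overlaps one of them. The union of a member with all the arcs $W_{z'}$ overlapping it is a subarc of diameter at most $3R/4$. Apply Step 1 to each such union. ∎

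### 4.3. Proof of Proposition 9

Let $\widehat Q$ be the dyadic square of side $\Lambda r(Q)$ containing $Q$. Call $Q\in\mathcal F$ *smooth* if
$$w_Q\le2w_{\widehat Q}\qquad\text{and}\qquad e(Q)\le\Lambda^{-8}\kappa(Q),$$
and *rough* otherwise.

**Rough squares.** Let $E_rw$ be the function equal to $w_Q$ on each dyadic square $Q$ of side $r$. The differences $E_rw-E_{2r}w$ are mutually orthogonal, and their squared $L^2$ norms sum to at most $\|w\|_2^2$.

If $w_Q>2w_{\widehat Q}$, then $\kappa(Q)^2\le4r(Q)^2(w_Q-w_{\widehat Q})^2$. So the sum of $\kappa(Q)^2$ over these squares is at most
$$4\sum_r\|E_rw-E_{\Lambda r}w\|_2^2\le4(\log\Lambda)\|w\|_2^2\lesssim N\log\Lambda.$$
By (5), the sum of $\kappa(Q)^2$ over the squares with $e(Q)>\Lambda^{-8}\kappa(Q)$ is $O(\Lambda^{15}N)$.

In a rough square, put all strands in one cluster. Then $L(Q)=0$, and by (3) we can take $L'(Q)=0$ and $I'(Q)=\eta^{-2}\kappa(Q)^2$. These numbers sum to $O(\eta^{-2}\Lambda^{15}N)=O(\eta^{-242}N)$.

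**Smooth squares: the clusters.** Give a direction in $\mathbb R/\pi\mathbb Z$ to each strand that has a guide and is not kinked. Use the direction of its own axis if it is straight, and that of any one of its guides otherwise.

Divide $\mathbb R/\pi\mathbb Z$ into $1/\eta$ equal intervals, rotated uniformly at random. The strands whose directions lie in one interval form a cluster. Each strand without a direction forms a cluster by itself.

**Smooth squares: the bound on $L$.** Consider the touchings in the core. At most $e(Q)^2$ of them involve no straight strand. By (3), only $O(k(Q)\kappa(Q))$ of them involve a kinked strand, since two curves touch at most once.

In any other touching, one strand is straight and is a guide of the other, and neither is kinked. So the two directions differ by less than $\gamma$, and the strands are separated with probability at most $\gamma/(\pi\eta)\le\eta$. Fix a rotation that separates at most $\eta T(Q)$ of these touchings. We can then take
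$$L'(Q)=e(Q)^2+k(Q)\kappa(Q).$$

By (5),
$$\sum_{Q\text{ smooth}}e(Q)^2\le\Lambda^{-8}\sum_{Q\in\mathcal F} e(Q)\kappa(Q)\lesssim N/\Lambda\le\eta^2N.$$
For smooth $Q$ we have $\kappa(Q)\le2\kappa(\widehat Q)/\Lambda$, and in particular $\kappa(\widehat Q)\ge1$. Group the smooth squares according to $P=\widehat Q$. Lemmas 11 and 8 give
$$\sum_{Q\text{ smooth}}k(Q)\kappa(Q)\lesssim\frac{\gamma^{-5}}{\Lambda}\sum_Pb_{3,\gamma^2/512}(P)\kappa(P)\lesssim\frac{\gamma^{-7}}{\Lambda}N=\eta^2N.$$

**Smooth squares: the bound on $I$.** We show that one can take $I'(Q)=0$. By (3) and (1), the number of pairs that include a non-straight strand is
$$O(e(Q)\kappa(Q)/\eta)\lesssim\eta\kappa(Q)^2\le\eta\int_Qw^2.$$

Now let $\sigma,\tau$ be intersecting straight strands in one cluster, and let $r=r(Q)$. Their axes pass within $h$ of a common point of $Q$ and make an angle of at most $\pi\eta$. So each $y\in\sigma^+\cap2Q$ is within $O(\eta r)$ of the axis of $\tau$. The projection of $y$ to that axis lies in $S$, hence between the ends of $\tau^+$. By connectedness, some point of $\tau^+$ has the same projection. Thus $y$ is within $O(\eta r)$ of $\tau^+$.

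Tile $2Q$ by $4/\eta^2$ squares $Q'$ of side $\eta r$. The arc $\sigma^+$ runs from $Q$ to $\partial(2Q)$, so it meets at least $1/(2\eta)$ tiles. For each such tile, both $\sigma^+$ and $\tau^+$ meet $CQ'$, where $C$ is an absolute constant.

An extension that meets $CQ'$ has length at least $\eta r$ in $(C+2)Q'$. Distinct straight strands have distinct extensions, so by Lemma 6 only $O(\kappa(Q')+1)$ straight strands have an extension meeting $CQ'$. By double counting and (1), the number of pairs $\sigma,\tau$ is at most a constant times
$$\eta\sum_{Q'}(\kappa(Q')+1)^2\lesssim\eta\int_{2Q}w^2+\frac1\eta\lesssim\eta\int_{2Q}w^2.$$
The last step uses $\int_Qw^2\ge\kappa(Q)^2\ge\eta^{-2}$. This proves Proposition 9. ∎

## 5. Proof of Proposition 5

Let $x,x_1,x_2$ be as in the proposition. Throughout, $x$ is assumed sufficiently large. Let $\eta$ be the power of two with
$$x^{-4\alpha}\le\eta<2x^{-4\alpha}.$$
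Let $\Lambda=\eta^{-16}\le x$ as before, and put
$$D=2^x/x,\qquad H=2^{0.9x}.$$

Take any configuration $\mathcal C_0$ with $T\ge2^xn$ whose ratio $M=X/T$ is at most $x$. We will prove that
$$f(x_1)+f(x_2)\le(1+O(\eta))M. \tag{7}$$
By Lemma 4, $f(x)<x$, so $M$ can be taken arbitrarily close to $f(x)$. Since $\eta=o(x^{-\alpha})$, inequality (7) implies the proposition.

### 5.1. A well-connected configuration

For any configuration, define
$$\Phi=T-\frac{X}{(1+\eta)M}-D(n-H).$$
The configuration $\mathcal C_0$ has $\Phi>0$, because $\eta/(1+\eta)\ge1/x$. It also has $n\ge2H$, because $T\le n^2/2$.

Among all configurations with $n\ge2H$ and $\Phi>0$, choose one with the fewest curves. These conditions depend only on $(n,T,X)$, so we may take it to be packed. Call it $\mathcal C$. From now on, $n,T,X,N$ refer to $\mathcal C$.

Since $\Phi>0$ and $n\ge 2H$,
$$X\le(1+\eta)MT,\qquad T\ge Dn/2. \tag{8}$$
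Together with $T\le n^2/2$ and Lemma 4, this gives
$$n\ge D,\qquad T\ge D^2/2,\qquad N\lesssim X\lesssim xT. \tag{9}$$

Minimality has two consequences.

**(a)** *Every curve touches more than $D$ others.* Otherwise deleting it would not decrease $\Phi$, and at least $D-1\ge2H$ curves would remain.

**(b)** *Suppose a square contains a whole curve in its interior. Suppose also that its boundary avoids the vertices of the drawing and meets the curves transversally in at most $H$ points. Then fewer than $2H^2$ touchings lie outside the square.*

To see (b), cut the curves along the boundary. This gives an inner and an outer configuration with $n_{\rm in}+n_{\rm out}\le n+H$. Hence $\Phi_{\rm in}+\Phi_{\rm out}\ge\Phi>0$. If both had at least $2H$ curves, both would have fewer than $n$, contradicting minimality. By (a), $n_{\rm in}>D\ge2H$. So $n_{\rm out}<2H$, which proves (b).

### 5.2. Cells

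Choose a set $\mathcal K$ of powers of two $K$ satisfying
$$x^2\,2^{x_1}\le K\le x^{-2}\,2^{x-x_2}, \tag{10}$$
such that consecutive members have ratio at least $x^2$. Since $x-x_1-x_2\ge x^{1-\alpha}$, we can arrange that
$$J:=|\mathcal K|\ge x^{1-2\alpha}.$$
Every $K\in\mathcal K$ satisfies $2^{x/4}\le K\le2^{3x/4}$.

Given a generic grid, a *$K$-cell* is a maximal dyadic square $Q$ such that $3Q$ meets fewer than $K$ curves. We have $3\le K\le n$, and no three curves share a point. So the $K$-cells tile the plane and their side lengths are bounded below. We keep only the finitely many cells that meet a curve.

Each $K$-cell $Q$ contains fewer than $K^2$ touchings. By maximality, the triple of its dyadic parent meets at least $K$ curves. That triple is contained in $7Q$.

Let $d_K(z)$ be the $K$-th smallest of the $\ell_\infty$-distances from $z$ to the curves. It does not depend on the grid. For a $K$-cell $Q$ of side $r$,
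$$r<d_K(z)\le4r\quad(z\in Q),\qquad r/2<d_K(z)\le5r\quad(z\in2Q). \tag{11}$$
Thus, for fixed $K$, every point lies in $O(1)$ of the squares $2Q$. By (1),
$$\sum_{K\text{-cells }Q}\ \int_{2Q}w^2\lesssim N. \tag{12}$$

We now choose the grid. Take $\xi$ uniformly in $[0,r_0]^2$, where $r_0$ is a power of two larger than the diameter of the drawing. Call a touching *$K$-peripheral* if it is not in the core of its $K$-cell.

By (11), the side of the $K$-cell containing a given touching is one of two values that do not depend on $\xi$. For each such value $r$, the touching is within $\eta r$ of a line of the grid of side $r$ with probability at most $4\eta$. So it is $K$-peripheral with probability at most $8\eta$. Fix a generic grid for which
$$\sum_{K\in\mathcal K}\#\{K\text{-peripheral touchings}\}\le9\eta JT. \tag{13}$$

Call a $K$-cell $Q$

* *heavy* if $\kappa(Q)>xK$;
* *enclosing* if it is not heavy and $4\Lambda Q$ contains a whole curve;
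* *active* otherwise.

**Lemma 12.** *For each $K\in\mathcal K$, the heavy and enclosing $K$-cells contain $O(\eta T)$ touchings in total. Every active $K$-cell is admissible and satisfies $\kappa(Q)\gtrsim K$. No square is an active $K$-cell for two different values of $K$.*

*Proof.* A heavy cell contains at most $K^2\le\kappa(Q)^2/x^2$ touchings. By (1) and (9), the heavy cells contain $O(N/x^2)=O(T/x)$ touchings in total.

Let $Q$ be a smallest enclosing cell, if there is one, and let $r$ be its side. By Lemma 6, $\mu(6\Lambda Q)\lesssim\Lambda^2rxK$. As $t$ runs through $(4\Lambda,6\Lambda)$, the half-side of $tQ$ increases by $\Lambda r$. So the average number of points in which the curves meet $\partial(tQ)$ is at most
$$\frac{\mu(6\Lambda Q)}{\Lambda r}\lesssim\Lambda xK=o(H).$$
Hence (b) applies to some $tQ$, and fewer than $2H^2$ touchings lie outside $6\Lambda Q$.

All enclosing cells have side at least $r$, so only $O(\Lambda^2)$ of them meet $6\Lambda Q$. Therefore the enclosing cells contain $O(H^2+\Lambda^2K^2)$ touchings in total. This is $O(\eta T)$, since $T\ge D^2/2$.

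Now let $Q$ be active. At least $K$ curves meet $7Q$, and each of them leaves $9Q$. Hence $\mu(9Q)\ge Kr(Q)$, and Lemma 6 gives
$$K\lesssim\kappa(Q)\le xK.$$
In particular $Q$ is admissible. These ranges are disjoint for different $K\in\mathcal K$, because their ratio is at least $x^2$. ∎

### 5.3. Choosing the scale

Apply Proposition 9 once, to the set of all active cells for all $K\in\mathcal K$. To each $K$ associate three nonnegative numbers:

* the number of $K$-peripheral touchings;
* the sum of $I'(Q)$ over the active $K$-cells;
* the sum of $L'(Q)$ over the active $K$-cells.

By (13), Proposition 9 and the last assertion of Lemma 12, their averages over $\mathcal K$ are
$$O(\eta T),\qquad O(\eta^{-242}N/J),\qquad O(\eta^2N/J).$$
By Markov's inequality, there is a $K$ for which each number is at most four times its average. Fix this $K$. From now on, "cell" means $K$-cell.

Let $I$ and $L$ be the sums of $I(Q)$ and $L(Q)$ over the active cells. We have $\eta^{-243}\le x^{0.972}\le J$ and $\eta x/J\le\eta x^{2\alpha}\le1$. Using (12) and (9), we obtain
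$$I\lesssim\eta N+\frac{\eta^{-242}N}J\lesssim\eta X,\qquad L\lesssim\eta T+\frac{\eta^2xT}J\lesssim\eta T. \tag{14}$$

Two pieces of a cell $Q$ *alternate* if both have their two ends on $\partial Q$ and the four ends alternate along $\partial Q$. Alternating pieces must cross in $Q$. Let $Y$ be the total number of alternating pairs of pieces, over all cells.

### 5.4. The fine configuration

Regard each cluster of each active cell as a configuration whose curves are its strands. Take the disjoint union of all these configurations, and call its parameters $n_1,T_1,X_1$.

A touching of $\mathcal C$ survives unless it is in a cell that is not active, is peripheral, or is counted by $L$. Hence
$$T_1\ge(1-O(\eta))T.$$
By (3), Lemma 12, (1) and (9),
$$n_1\lesssim\frac1\eta\sum_{Q\text{ active}}\kappa(Q)\lesssim\frac1{\eta K}\sum_{Q\text{ active}}\kappa(Q)^2\lesssim\frac{xT}{\eta K}.$$
By (10), $T_1/n_1\gtrsim\eta x\,2^{x_1}$. Since $\eta x\to\infty$, we get $T_1/n_1\ge2^{x_1}$.

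Choose one crossing from each alternating pair. These $Y$ crossings are distinct. Such a crossing survives only if its two pieces are strands in a common cluster, and there are at most $I$ such pairs. Thus $X_1\le X-Y+I$. By (14),
$$f(x_1)\le\frac{X_1}{T_1}\le\frac{X-Y+O(\eta X)}T. \tag{15}$$

### 5.5. The coarse configuration

Select each curve of $\mathcal C$ independently with probability $q=\eta/K$, and delete the others. Then modify every cell $Q$ that meets exactly two selected curves, provided these two curves are not a touching pair of $\mathcal C$. The modification is as follows.

* Redraw the pieces that have both ends on $\partial Q$, keeping their ends fixed, so that two of them cross once if they alternate and are disjoint otherwise. To do this, identify $Q$ with a round disc, use chords, and take a polygonal version of the resulting drawing.
* Replace each piece that has only one end on $\partial Q$ by a short stub at that end, meeting nothing else.

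By (a), no curve lies entirely in a cell, so all pieces are covered by these two cases.

Pieces of the same curve do not alternate, so the curves remain simple. No cell that meets both curves of a selected touching pair is modified, so every such pair still touches. The result is a configuration, possibly empty. Its parameters $n_2,T_2,X_2$ satisfy
$$\mathbb E\,n_2=qn,\qquad\mathbb E\,T_2=q^2T.$$

Fix a cell $Q$ and two curves meeting it that do not touch. Suppose they have $j$ crossings and $j'$ alternating pairs of pieces in $Q$. Both are selected with probability $q^2$. Given this, a third curve meeting $Q$ is selected with probability at most $Kq=\eta$. If that happens they keep their $j$ crossings in $Q$, and otherwise they have $j'$. Summing over all cells and pairs,
$$\mathbb E\,X_2\le q^2(Y+\eta X).$$

There are finitely many samples, and their probabilities are rational. A disjoint union of the outcomes, with suitable multiplicities, is therefore a configuration whose parameters are proportional to the three expectations. By (8) and (10), its ratio of touchings to curves is
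$$\frac{qT}n\ge\frac{\eta D}{2K}\ge\frac{\eta x}2\,2^{x_2}\ge2^{x_2}.$$
Consequently
$$f(x_2)\le\frac{Y+\eta X}T. \tag{16}$$

Adding (15) and (16) cancels $Y$. With (8), we obtain
$$f(x_1)+f(x_2)\le(1+O(\eta))\frac XT\le(1+O(\eta))M.$$
This is (7). It proves Proposition 5, and hence Theorems 1 and 2. ∎

**Remark.** The same bound holds for pairs of curves that meet any positive finite number of times but never cross, as in the journal version of [13]. One pulls each such pair apart at all but one of its common points and applies Theorem 1. As with the classical crossing lemma (see [7]), some hypothesis of the form $T\ge Cn$ is necessary, since $n$ circles can have $3n-6$ touchings and no crossings.
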